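\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\rl}{\mathrm{L}}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\fz}{\mathbb{F}}
\newcommand{\ez}{\mathbb{E}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\uu}{\mathcal{U}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tens}{\mathbin{\overline{\otimes}}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\pt}{\tilde p}

\begin{document}

\title{\boldmath\textbf{Free absorption and failure of W$^*$-superrigidity for groups with decaying $\ell^2$-cocycles}}
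\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that $\rl\Gamma\cong\rl\Gamma*\rl\fz_\infty$ for every non-amenable i.c.c.\ group $\Gamma$ that has an unbounded 1-cocycle with finite second moment into its regular representation. This hypothesis is a quantitative form of having positive first $\ell^2$-Betti number. It holds for groups that split over a finite subgroup, for hyperbolic groups of conformal dimension less than $2$, for many Coxeter groups, and for finitely presented groups with positive first $\ell^2$-Betti number and second Novikov--Shubin invariant greater than $2$. Each such group shares its von Neumann algebra with continuum many non-isomorphic groups.
\end{abstract}

\section{Introduction and main result}

The left translation operators $(u_g)_{g\in\Gamma}$ on $\ell^2(\Gamma)$ generate the von Neumann algebra $\rl\Gamma$ of a countable group $\Gamma$ \cite{MvN43}. For infinite $\Gamma$, this algebra is a II$_1$ factor exactly when all non-trivial conjugacy classes are infinite (i.c.c.). A basic problem is to decide how much of $\Gamma$ can be read from $\rl\Gamma$.

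At one extreme are the \emph{W$^*$-superrigid} groups, for which $\rl\Lambda\cong\rl\Gamma$ forces $\Lambda\cong\Gamma$. The first ones were found in \cite{IPV10}. Later examples include left-right wreath products \cite{BV12,Be14}, certain amalgamated free products \cite{CI17} and certain property (T) groups \cite{CIOS21}, although property (T) alone does not suffice \cite{Zh26}. At the other extreme, all i.c.c.\ amenable groups give the same factor \cite{Co76}, and free products of infinite amenable groups give free group factors \cite{Dy93}. Recently, Shlyakhtenko showed that closed hyperbolic surface groups also give free group factors \cite{Sh26}, and it was proved in \cite{OAI26} that all free group factors are isomorphic.

Free groups and surface groups have positive first $\ell^2$-Betti number. By \cite{BV97,PT07}, the condition $\beta_1^{(2)}(\Gamma)>0$ means that $\Gamma$ is non-amenable and has an unbounded \emph{1-cocycle} into the left regular representation $\lambda$, i.e.\ an unbounded map $c:\Gamma\to\ell^2_\rz(\Gamma)$ with $c(gh)=c(g)+\lambda_gc(h)$. Such cocycles have mostly served to prove rigidity. Peterson used them to show that $\rl\Gamma$ is prime \cite{Pe09}. Berbec used them to show that $(\zz/2\zz)^{(\Gamma)}\rtimes(\Gamma\times\Gamma)$ is W$^*$-superrigid when $\Gamma$ is moreover i.c.c., weakly amenable and has finite subgroups of bounded order \cite{Be14}.

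In this paper we ask what $\rl\Gamma$ remembers of the group $\Gamma$ itself. We show that, as soon as the cocycle has a mild decay, $\rl\Gamma$ cannot tell $\Gamma$ from $\Gamma*\zz$.

\begin{definition}\label{def.moment}
A 1-cocycle $c:\Gamma\to\ell^2_\rz(\Gamma)$ has \emph{finite second moment} if there is a symmetric generating set $\Sigma\subset\Gamma$, possibly infinite, whose word length $|\cdot|$ satisfies
$$\sup_{s\in\Sigma}\ \sum_{k\in\Gamma}(1+|k|)^2\,|c(s)(k)|^2<\infty .$$
\end{definition}

\begin{theorem}\label{thm.main}
Let $\Gamma$ be a countable non-amenable i.c.c.\ group that admits an unbounded 1-cocycle with finite second moment. Then
$$\rl\Gamma\cong\rl\Gamma*\rl\fz_\infty .$$
Consequently $\rl\Gamma\cong\rl(\Gamma*\fz_n)$ for all $1\le n\le\infty$, and there are $2^{\aleph_0}$ pairwise non-isomorphic countable groups $\Lambda$ with $\rl\Lambda\cong\rl\Gamma$.
\end{theorem}

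To state the main examples, recall that a finite presentation $\langle X\mid R\rangle$ of $\Gamma$ has a Fox Jacobian $J=(\partial r/\partial x)_{r\in R,x\in X}$, which is a matrix over $\zz\Gamma$. The second Novikov--Shubin invariant of $\Gamma$ is \emph{greater than $2$} if
\begin{equation}\label{eq.NS}
(\mathrm{Tr}\otimes\tau)\big(1_{(0,t]}(|J|)\big)=O(t^\alpha)\ \text{ as }t\to0,\ \text{ for some }\alpha>2,
\end{equation}
see \cite[Chapter 2]{Lu02}. This is the case, for instance, if $J$ has closed range on $\ell^2(\Gamma)^X$.

\begin{theorem}\label{thm.examples}
The conclusions of Theorem \ref{thm.main} hold for every countable non-amenable i.c.c.\ group $\Gamma$ in one of the following classes:
\begin{enumerate}
\item amalgamated free products $\Gamma_1*_{\Gamma_0}\Gamma_2$ with $\Gamma_1\ne\Gamma_0\ne\Gamma_2$, and HNN extensions $\mathrm{HNN}(\Gamma_1,\Gamma_0,\theta)$, where $\Gamma_0$ is finite;
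\item hyperbolic groups whose boundary has Ahlfors regular conformal dimension less than $2$;
\item Coxeter groups of finite rank $n$ whose Coxeter matrix satisfies $\sum_{s<t}1/m_{st}<n-2$;
\item finitely presented groups with $\beta_1^{(2)}(\Gamma)>0$ and second Novikov--Shubin invariant greater than $2$.
\end{enumerate}
\end{theorem}

By (1), no non-trivial free product that is i.c.c.\ is W$^*$-superrigid, however rigid its two free factors are. Class (3) contains the Coxeter groups whose first $\ell^2$-Betti number is shown to be positive by applying \cite[Theorem 3.2]{PT07} to the Coxeter presentation. These are the examples singled out in \cite{Be14}. Many of them are not hyperbolic, and when all $m_{st}$ are finite they have Serre's property (FA). So $\Gamma$ may have no splitting at all while $\rl\Gamma$ is a free product. In all cases, it follows from \cite{Io12} that $\rl\Gamma$ has no Cartan subalgebra.

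For finitely presented sofic groups, the condition $\beta_1^{(2)}(\Gamma)>0$ is necessary for the conclusion. Otherwise $\rl\Gamma$ is strongly 1-bounded \cite{Sh15,HJK21}, which $\rl\Gamma*\rl\fz_\infty$ is not \cite{Ju07}. We do not prove that $\beta_1^{(2)}(\Gamma)>0$ alone is sufficient, and we leave this open. The moment condition is used at a single point, Lemma \ref{lem.matrix}.

\subsection*{Structure of the proof}

Put $M=\rl\Gamma$ and write $\mm=M*\rl\fz_\infty$ as the algebra generated by $M$ and free circular elements $z_1,z_2,\ldots$ We construct automorphisms $\theta$ of $\mm$ that hardly move a given finite subset of $M$, while $\theta(M)$ almost contains a given $z=z_l$. A limit of products of such automorphisms maps $M$ onto $\mm$.

This scheme, in which a trace-preserving flow moves a long word much more than it moves the generators, comes from \cite{OAI26}, and class (1) is the one closest to that paper. We do not use its theorem, and the case $\Gamma=\fz_2$ gives another proof of it. Trace-preserving derivations were exponentiated by Voiculescu in \cite{Vo02}. Deformations obtained by inserting a semicircular element into a derivation appear in \cite{Sh09} and, for finitely supported cocycles, in \cite{DI12}.

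Two difficulties arise for a general group. First, the cocycle has infinite support, so that the flow is not given by a polynomial differential equation. We obtain it from an essential self-adjointness estimate on the Fock space. Secondly, $\beta_1^{(2)}(\Gamma)$ can be arbitrarily small, so that the flow cannot steer a whole unitary $u_w$. We show that it can steer a thin \emph{row} $pu_w$, where $p\in M$ is a suitable small projection. More precisely, we find long words $w$ and flows whose generator $\delta$ is small on the given finite set and satisfies
\begin{equation}\label{eq.rotation}
\delta(pu_w)\approx pz,\qquad \delta(pz)\approx-pu_w,\qquad \delta((1-p)z)\approx0 .
\end{equation}
A quarter turn takes $pu_w$ to $pz$ and leaves the other rows of $z$ in place. Thus $z$ can be absorbed one row at a time.

Section 2 contains preliminaries, and Section 3 provides the cocycles needed for Theorem \ref{thm.examples}. The flows are constructed in Section 4, the words $w$ and projections $p$ in Section 5. In Section 6 we establish \eqref{eq.rotation} and conclude.

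\section{Preliminaries}

\subsection{Cocycles}

Throughout, a \emph{cocycle} is a 1-cocycle into $\ell^2_\rz(\Gamma)$. A cocycle is bounded if and only if it is \emph{inner}, i.e.\ of the form $g\mapsto\lambda_g\xi-\xi$. We write $M=\rl\Gamma$, identify $\ell^2(\Gamma)$ with $\rl^2(M)$ and denote by $x(k)=\tau(u_k^*x)$ the Fourier coefficients of $x$. If $c$ is a cocycle and $h\in\rz\Gamma$, then $g\mapsto c(g)h$ is again a cocycle. It has finite second moment whenever $c$ does.

\subsection{Inner amenability}

A group with $\beta_1^{(2)}(\Gamma)>0$ is not inner amenable \cite{CSU16,TD20}. For i.c.c.\ $\Gamma$, this says that there are a finite set $K\subset\Gamma$ and $C>0$ with
\begin{equation}\label{eq.gap}
\norm{x-\tau(x)1}_2^2\le C\sum_{g\in K}\norm{u_gxu_g^*-x}_2^2\quad\text{for all }x\in\rl^2(M).
\end{equation}

\subsection{Semicircular systems}

We refer to \cite{VDN92} for the following facts. Let $(S_j)_{j\ge1}$ be a free family of standard semicircular elements, free from $M$, and put
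$$\mm=M*\{S_j\mid j\ge1\}''\cong M*\rl\fz_\infty,\qquad z_l=(S_{2l-1}+iS_{2l})/\sqrt2 .$$
The $z_l$ are circular elements of norm $2$. The $*$-algebra $\cA$ generated by $\cz\Gamma$ and the $S_j$ is the algebraic free product of $\cz\Gamma$ and $\cQ=\cz\langle S_1,S_2,\ldots\rangle$.

The elements $u_gS_ju_g^*$ form a free semicircular family, so $\rl^2(\mm)$ has a Fock space decomposition $\bigoplus_{n\ge0}H_n$. The space $H_n$ has an orthonormal basis of \emph{Wick words}, which we denote by
$$v=(g_0,j_1,g_1,\ldots,j_n,g_n),\qquad g_i\in\Gamma,\ j_i\ge1 .$$
The word $v$ is the monomial $u_{g_0}S_{j_1}u_{g_1}\cdots S_{j_n}u_{g_n}$ plus a linear combination of monomials of lower degree and the same parity in the $S_j$. The Wick words span $\cA$. Write $W(j_1,\ldots,j_n)\in\cQ$ for the Wick word with all $g_i=e$. We use two standard properties.
\begin{itemize}
\item[(W1)] If $P_i\in\cQ\cap H_{n_i}$ with $n_i\ge1$, and $g_1,\ldots,g_{r-1}\ne e$, then $u_{g_0}P_1u_{g_1}\cdots P_ru_{g_r}$ belongs to $H_{n_1+\cdots+n_r}$.
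\item[(W2)] Every derivation $\delta$ on $\cQ$ satisfies
$$\delta W(j_1,\ldots,j_n)=\sum_{i}W(j_1,\ldots,j_{i-1})\,\delta(S_{j_i})\,W(j_{i+1},\ldots,j_n).$$
\end{itemize}

If $X$ is one of $S_j,z_l,z_l^*$, then $a\otimes b\mapsto aXb$ is an isometry of $\rl^2(M)\otimes\rl^2(M)$ into $H_1$. The ranges for $z_l$ and $z_l^*$ are orthogonal. For $f\in\ell^2(\Gamma)$ and $\eta$ in the linear span of the sets $MS_jM$, we put
$$f\cdot\eta=\sum_{k\in\Gamma}f(k)\,u_k\eta u_k^*\in H_1 .$$
Since the $u_k$ are orthonormal, for $a,b,b'\in M$ we have
\begin{equation}\label{eq.basic}
\norm{a\,(f\cdot(bXb'))}_2\le\norm{f}_2\,\norm{a}\,\norm{b}\,\norm{b'},
\end{equation}
and any one of the three operator norms on the right may be replaced by the $2$-norm.

\section{Groups having cocycles with finite second moment}

\begin{proposition}\label{prop.examples}
Every group in Theorem \ref{thm.examples} admits an unbounded cocycle with finite second moment.
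\end{proposition}

\begin{proof}
(1) For $\Gamma_1*_{\Gamma_0}\Gamma_2$, take $\Sigma=\Gamma_1\cup\Gamma_2$. Put $c(g)=1_{g\Gamma_0}-1_{\Gamma_0}$ on $\Gamma_1$ and $c=0$ on $\Gamma_2$. These cocycles agree on $\Gamma_0$, so they extend to $\Gamma$. If $g_i\in\Gamma_i\setminus\Gamma_0$, the normal form theorem gives $\norm{c((g_1g_2)^n)}_2^2=2n|\Gamma_0|$. For an HNN extension with relations $tat^{-1}=\theta(a)$, $a\in\Gamma_0$, take $\Sigma=\Gamma_1\cup\{t^{\pm1}\}$, $c=0$ on $\Gamma_1$ and $c(t)=1_{\theta(\Gamma_0)}$. Then $\norm{c(t^n)}_2^2=n|\Gamma_0|$. In both cases the vectors $c(s)$, $s\in\Sigma$, are uniformly bounded and supported in the ball of radius $2$.

\medskip
(2) We use the cocycles of \cite{BP03}. Let $\Sigma$ be finite, and let $d$ be an Ahlfors $Q$-regular metric on $\partial\Gamma$, with $Q<2$, that is quasisymmetric to a visual metric. For $k\in\Gamma$, let $O(k)\subset\partial\Gamma$ consist of the endpoints of the geodesic rays from $e$ passing within a fixed large distance of $k$. We can choose $\xi_k\in O(k)$ such that $\xi_{ks}\in O(k)$ for all $s\in\Sigma$.

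The shadows $O(k)$ with $|k|=n$ have bounded overlap and are comparable to visual balls of radius exponentially small in $n$. Quasisymmetries of uniformly perfect compact spaces preserve balls up to bounded distortion and are H\"older \cite[Chapters 10, 11]{He01}. So the $d$-diameters $r_k$ of the shadows satisfy $r_k\le Ce^{-\eps|k|}$ and, by Ahlfors regularity, $\sum_{|k|=n}r_k^Q\le C$.

Fix $\xi\in\partial\Gamma$, and put $f(k^{-1})=d(\xi_k,\xi)$ and $c(g)=\lambda_gf-f$. For $s\in\Sigma$, we get $|c(s)(k^{-1})|\le r_k$, whence
$$\sum_k(1+|k|)^2|c(s)(k)|^2\le C'\sum_n(1+n)^2e^{-(2-Q)\eps n}<\infty .$$
If $c$ were inner, $f$ would be a constant plus an $\ell^2$ function. This is impossible, because $f(k^{-1})\to d(\eta,\xi)$ as $k\to\eta\in\partial\Gamma$.

\medskip
(3) Let $\Sigma$ be the Coxeter generating set. For $q\ge1$, let $V\subset\ell^2(\Gamma)$ be the $\ell^2$-space with weight $q^{|k|}$. By \cite[Sections 4, 5]{DDJO07}, $V$ is the standard module of the tracial Hecke--von Neumann algebra with parameter $q$, acting on the right. If $T\subset\Sigma$ generates a finite group $\Gamma_T$, the left $\Gamma_T$-invariant functions form a closed submodule $V^T$ of dimension $1/\Gamma_T(q)$, where $\Gamma_T(q)=\sum_{k\in\Gamma_T}q^{|k|}$.

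For $m_{st}<\infty$, the space $V^s+V^t$ is closed, since the same finite-dimensional configuration is repeated on every coset of $\Gamma_{\{s,t\}}$. Consider
$$Z=\Big\{(\xi_s)\in\bigoplus_{s\in\Sigma}V/V^s\ \Big|\ \xi_s-\xi_t\in V^s+V^t\text{ whenever }m_{st}<\infty\Big\}.$$
Being the kernel of a module map, $Z$ satisfies
$$\dim Z\ge\frac{nq}{1+q}-\sum_{s<t,\ m_{st}<\infty}\Big(1-\frac2{1+q}+\frac1{\Gamma_{\{s,t\}}(q)}\Big).$$
At $q=1$, the right hand side is $n/2-\sum_{s<t}1/(2m_{st})>1$. Let $\mu=n^{-1}\sum_s\lambda_s$. By non-amenability, $\norm\mu<1$ on $\ell^2(\Gamma)$. Fix $q>1$ so close to $1$ that $\dim Z>1$ and $\sqrt q\,\norm\mu<1$. Then some $(\xi_s)\in Z$ is not in the diagonal image of $V$, and we may take it real.

The formula $c(s)=\lambda_s\xi_s-\xi_s$ defines a cocycle, because on each finite dihedral subgroup $\Gamma_{\{s,t\}}$ it is implemented by one vector. Its values lie in $V$, so it has finite second moment. Suppose that $c(g)=\lambda_g\xi-\xi$ with $\xi\in\ell^2(\Gamma)$. Then $(1-\mu)\xi\in V$. The norm of $\mu$ on $V$ is at most $\sqrt q\,\norm\mu<1$, so $\xi\in V$. But then $\xi_s\equiv\xi$ modulo $V^s$ for all $s$, a contradiction.

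\medskip
(4) Evaluation on $X$ identifies the complexified space of cocycles with $\ker J\subset\ell^2(\Gamma)^X$. Let $P$ be the orthogonal projection onto $\ker J$. It is a matrix over $M$ with real Fourier coefficients, and its columns generate $\ker J$ as a right $M$-module. The inner cocycles form a proper closed submodule, so some column of $P$ is an unbounded cocycle.

We may assume that $J\ne0$ and that $2<\alpha<4$ in \eqref{eq.NS}. Define $f_n$ by $f_n(\sin t)=(\sin nt/(n\sin t))^2$. This is an even polynomial of degree $2n-2$, with $f_n(0)=1$ and $0\le f_n(t)\le\min(1,(nt)^{-2})$ on $(0,1]$. By \eqref{eq.NS},
$$\norm{P-f_n(|J|/\norm J)}_2^2=O(n^{-\alpha}).$$
The entries of $f_n(|J|/\norm J)$ are supported in a ball of radius $O(n)$. Hence each entry $x$ of $P$ satisfies $\sum_{|k|>n}|x(k)|^2=O(n^{-\alpha})$. Since $\alpha>2$, the second moment is finite.
\end{proof}

\section{Cocycles and semicircular deformation}

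Fix a cocycle $D$ with finite second moment relative to $\Sigma$, and a finite sum
$$\kappa=\sum\kappa_{a,j,b}\,u_aS_ju_b\qquad\text{with }\kappa^*=-\kappa .$$
The cocycle relation shows that
\begin{equation}\label{eq.delta}
\delta(u_g)=(D(g)\cdot\kappa)\,u_g
\end{equation}
defines a derivation $\cz\Gamma\to H_1$. It preserves adjoints, because $D$ is real. The number $\tau(\delta(u_g)S_j)$ vanishes unless $g=(ba)^{-1}$ for some $a,b$ with $\kappa_{a,j,b}\ne0$. So there are unique elements $\zeta_j=\zeta_j^*\in\cz\Gamma$ with
$$\tau(u_g\zeta_j)=\tau(\delta(u_g)S_j)\quad\text{for all }g\in\Gamma .$$
Note that $\tau(\zeta_j)=0$, and that $\zeta_j=0$ if $S_j$ does not occur in $\kappa$. Putting $\delta(S_j)=-\zeta_j$, we extend $\delta$ to a $*$-derivation $\delta:\cA\to\rl^2(\mm)$.

\begin{theorem}\label{thm.flow}
The operator $\delta$ is essentially skew-adjoint on $\cA$. The unitaries $\alpha_t=\exp(t\bar\delta)$ of $\rl^2(\mm)$ restrict to trace-preserving automorphisms of $\mm$.
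\end{theorem}

We first prove two lemmas.

\begin{lemma}\label{lem.trace}
We have $\tau(\delta x)=0$ for all $x\in\cA$. Hence $\ip{\delta x}{y}=-\ip{x}{\delta y}$ for all $x,y\in\cA$.
\end{lemma}

\begin{proof}
By the Leibniz rule, $\tau\circ\delta$ vanishes on commutators. Modulo commutators, $\cA$ is spanned by the $u_g$, the Wick words in $\cQ$, and the cyclically reduced products
$$x=u_{g_1}P_1\cdots u_{g_r}P_r ,$$
where $g_i\ne e$ and $P_i\in\cQ$ is a Wick word of degree $n_i\ge1$. We have $\tau(\delta u_g)=0$ because $\delta u_g\in H_1$. For $P\in\cQ$, we have $\tau(\delta P)=0$ because each $\zeta_j$ has trace zero and is free from $\cQ$.

Let $x$ be as above and $n=\sum n_i$. Expand $\tau(\delta x)$, using (W2) and cyclic permutations. By (W1), a term in which $\delta$ falls on $u_{g_i}$ has the form $\tau(\delta(u_{g_i})y)$ with $y\in H_n$. A term in which $\delta$ falls on $P_i$ has the form $-\tau(\zeta_jy)$ with $y\in H_{n-1}$. All these terms vanish unless $n=1$. If $n=1$, then $x=u_gS_j$, and $\tau(\delta x)=0$ by the definition of $\zeta_j$. The last assertion follows from $\tau(\delta(y^*x))=0$.
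\end{proof}

The derivation $\delta$ raises the degree by at most one and changes its parity. Being skew-symmetric, it therefore maps $\cA\cap H_n$ into $H_{n+1}\oplus H_{n-1}$. So, as a matrix in the basis of Wick words,
$$\delta=L-L^*,$$
where $L$ is the part that raises the degree. It can be read off from the terms of top degree. For $v=(g_0,j_1,\ldots,j_n,g_n)$,
\begin{equation}\label{eq.L}
Lv=\sum_{a,j,b}\kappa_{a,j,b}\sum_{i=0}^n\sum_{k\in\Gamma}D(g_i)(k)\ \big(g_0,\ldots,j_i,\ ka,\,j,\,bk^{-1}g_i,\ j_{i+1},\ldots,g_n\big).
\end{equation}
Define the \emph{weight} of $v$ as $N(v)=\sum_{i=0}^n(1+|g_i|)$, and let $A$ be the maximum of $1+|a|+|b|$ over the terms of $\kappa$. By the triangle inequality,
\begin{equation}\label{eq.down}
L(v',v)\ne0\quad\Longrightarrow\quad N(v)\le N(v')+A .
\end{equation}

\begin{lemma}\label{lem.matrix}
There is a constant $C$ such that, for all $R\ge1$, the matrix
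$$K_R(v',v)=|L(v',v)|\,\big(1+|N(v')-N(v)|\big)\,1_{\{N(v)\le R\}}$$
defines an operator of norm at most $CR$.
\end{lemma}

\begin{proof}
It suffices to treat a single triple $(a,j,b)$ in \eqref{eq.L}, with coefficient $1$. For each $g\in\Gamma$, fix a geodesic expression $g=s_1\cdots s_{|g|}$ over $\Sigma$, and put $\pi_l=s_1\cdots s_{l-1}$. Then $D(g)=\sum_{l=1}^{|g|}\lambda_{\pi_l}D(s_l)$.

Call a \emph{move} a quadruple $(v,i,l,k')$, where $N(v)\le R$, $g_i$ is a letter of $v$, $1\le l\le|g_i|$ and $k'\in\Gamma$. Its \emph{result} is the word $v'$ appearing in \eqref{eq.L} for $k=\pi_lk'$, where $\pi_l$ and $s_l$ refer to $g_i$. Since $|k|+|k^{-1}g_i|\le|g_i|+2|k'|$, we have $|N(v')-N(v)|\le A+2|k'|$. So, for non-negative vectors $\xi$ and $\eta$,
$$\ip{K_R\xi}{\eta}\le(A+2)\sum_{\text{moves}}\xi(v)\,(1+|k'|)\,|D(s_l)(k')|\,\eta(v').$$
We apply the Cauchy--Schwarz inequality. For each $v$ there are at most $R$ pairs $(i,l)$. Thus, if $C_0$ is the supremum in Definition \ref{def.moment},
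$$\sum_{\text{moves}}\xi(v)^2(1+|k'|)^2|D(s_l)(k')|^2\le C_0R\,\norm\xi^2 .$$
It remains to show that each word $v'$ is the result of at most $(A+5)R$ moves.

Let $h_0,\ldots,h_{n+1}$ be the group letters of $v'$. Given $v'$ and $i$, we recover $k=h_ia^{-1}$. We also recover $v=v^{(i)}$, which is obtained by merging $h_i$ and $h_{i+1}$ into the letter $g^{(i)}=h_ia^{-1}b^{-1}h_{i+1}$. After that, $l$ determines $k'$. So the number of moves with result $v'$ is at most $\sum_{i\in I}|g^{(i)}|$, where $I=\{i\mid N(v^{(i)})\le R\}$.

Suppose that $I$ is non-empty and fix $i_0\in I$. The letters $h_i$ with $i\ne i_0,i_0+1$ are letters of $v^{(i_0)}$, so the sum of $1+|h_i|$ over them is at most $R$. Since $|g^{(i)}|\le|h_i|+|h_{i+1}|+A$, the indices with $|i-i_0|\ge2$ contribute at most $(A+2)R$. Each of the at most three other indices in $I$ contributes at most $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.flow}]
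By Lemma \ref{lem.matrix} and \eqref{eq.down}, both $L$ and $L^*$ are bounded on the span of the words of weight at most $R$. So every vector supported on words of bounded weight lies in the domain of $\bar\delta$, which acts on it by the matrix $L-L^*$.

Let $\chi_R$ be the diagonal operator with entries $\min(1,\max(0,2-N(v)/R))$. The $(v',v)$ entry of $[L,\chi_R]$ is bounded by $R^{-1}|L(v',v)|\,|N(v')-N(v)|$. By \eqref{eq.down}, it vanishes unless $N(v)\le2R+A$. Hence Lemma \ref{lem.matrix} shows that the matrices $[\delta,\chi_R]$, $R\ge1$, define uniformly bounded operators.

Take $\eta$ in the domain of $\delta^*$. The rows of $L-L^*$ are square summable, and comparing coordinates gives
$$\bar\delta(\chi_R\eta)=-\chi_R\delta^*\eta+[\delta,\chi_R]\eta .$$
The right hand side stays bounded as $R\to\infty$, while $\chi_R\eta\to\eta$. The graph of $\bar\delta$ is weakly closed, so $\eta$ is in the domain of $\bar\delta$. Thus $\bar\delta$ is skew-adjoint.

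The unitaries $\alpha_t$ fix $1$ and commute with the adjoint operation. We show that they preserve the positive cone $\rl^2(\mm)_+$, by the usual argument for invariant convex sets. Let $x=x^*\in\cA$. For every polynomial $F$, we have $\tau(F'(x)\delta x)=\tau(\delta F(x))=0$. By uniform approximation, $\ip{\delta x}{f(x)}=0$ for $f(t)=\min(t,0)$.

On self-adjoint vectors, $\xi\mapsto f(\xi)$ is the nearest point projection onto $-\rl^2(\mm)_+$. It is therefore continuous, and it is the gradient of $\frac12\mathrm{dist}(\xi,\rl^2(\mm)_+)^2$. By continuity, $\ip{\bar\delta\xi}{f(\xi)}=0$ for all self-adjoint $\xi$ in the domain of $\bar\delta$. So the distance from $\alpha_t\xi$ to the cone does not depend on $t$. By density, $\alpha_t$ preserves the cone.

The same argument applies to $\mathrm{id}\otimes\delta$ on $\mathrm M_r(\cz)\otimes\cA$. Hence $\alpha_t$ restricts to a unital completely positive map of $\mm$, whose inverse $\alpha_{-t}$ is of the same kind. By the Schwarz inequality, such a map is a $*$-automorphism. It preserves the trace because it is unitary and fixes $1$.
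\end{proof}

\section{Long words and their rows}

From now on, $\Gamma$ is as in Theorem \ref{thm.main} and $c$ is an unbounded cocycle with finite second moment.

\begin{lemma}\label{lem.words}
There are cocycles $D_m$ with finite second moment, elements $w_m\in\Gamma$ and elements $x_m\in M$ with $\tau(x_m)=1$ and $\sup_m\norm{x_m}<\infty$, such that
$$\norm{D_m(g)}_2\to0\ \text{ for every }g\in\Gamma\qquad\text{and}\qquad\norm{D_m(w_m)-x_m}_2\to0 .$$
\end{lemma}

\begin{proof}
There is a finitely generated non-amenable subgroup $\Lambda<\Gamma$ on which $c$ is not inner. Otherwise, the vectors implementing $c$ on these subgroups would all coincide, and $c$ would be inner.

Let $\mu$ be the uniform measure on a finite symmetric generating set of $\Lambda$. By Kesten's theorem, $1-\lambda(\mu)$ is invertible. So there is a $\xi\in\ell^2_\rz(\Gamma)$ such that the cocycle $b(g)=c(g)+\lambda_g\xi-\xi$ satisfies $\sum_s\mu(s)b(s)=0$. It does not vanish on $\Lambda$. Choose a projection $r\in M$, of trace close to $1$, such that $b(s)r\in M$ for all $s$ in the support of $\mu$ and
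$$\sigma:=\sum_s\mu(s)\norm{b(s)r}_2^2>0 .$$
Let $K$ be the maximum of the operator norms $\norm{b(s)r}$.

Let $g_m=s_1\cdots s_m$ be the random walk with law $\mu$. Then
$$Y_m=b(g_m)r=\sum_{j=1}^mu_{g_{j-1}}b(s_j)r$$
is a martingale with increments of norm at most $K$, and $\ez\norm{Y_m}_2^2=m\sigma\le mK^2$. Expand $\tau(|Y_{j+1}|^4)$ in terms of $Y_j$ and the increment. The terms that are linear in the increment have mean zero, so
$$\ez\,\tau(|Y_{j+1}|^4)\le\ez\,\tau(|Y_j|^4)+(6j+4\sqrt j+1)K^4 .$$
Thus $\ez\,\tau(|Y_m|^4)\le11K^4m^2$. Let $q_m$ be the spectral projection of $Y_mY_m^*$ for $[m\sigma/2,\infty)$. By the Cauchy--Schwarz inequality,
$$m\sigma\le m\sigma/2+(\ez\,\tau(q_m))^{1/2}(11K^4m^2)^{1/2},$$
so $\ez\,\tau(q_m)\ge\rho:=\sigma^2/(44K^4)$.

For each $m$, choose an outcome $w_m$ of $g_m$ for which $\tau(q_m)\ge\rho$. For this outcome, put
$$x_m=\tau(q_m)^{-1}q_m,\qquad h_m=r\,Y_m^*(Y_mY_m^*)^{-1}x_m ,$$
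where the inverse is taken on the range of $q_m$. Then $b(w_m)h_m=x_m$ and $\norm{h_m}\le\rho^{-1}(2/m\sigma)^{1/2}\to0$. Hence $\norm{c(g)h_m}_2\to0$ for all $g$, and
$$\norm{c(w_m)h_m-x_m}_2\le2\norm\xi_2\norm{h_m}\to0 .$$
By Kaplansky's density theorem, we can replace $h_m$ by elements of $\cz\Gamma$ and keep both limits. Finally, replace the Fourier coefficients of $h_m$ and $x_m$ by their real parts. This keeps both limits, since $c$ is real, and does not increase $\norm{x_m}$. Put $D_m(g)=c(g)h_m$.
\end{proof}

Fix such sequences and a free ultrafilter $\omega$ on $\mathbb N$. A \emph{matrix subalgebra} is a unital subalgebra isomorphic to some $\mathrm M_n(\cz)$. The next proof follows Popa's method in \cite{Po81}.

\begin{lemma}\label{lem.matrixalg}
For every $\eps>0$, there is a matrix subalgebra $B\subset M$, of arbitrarily large dimension, such that
$$\lim_{m\to\omega}\sum_{k\ne e}|x_m(k)|^2\,\norm{E_{B'\cap M}(u_k)}_2^2\le\eps .$$
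\end{lemma}

\begin{proof}
Let $\Delta:M\to M\tens M$ be the comultiplication, given by $\Delta(u_k)=u_k\otimes u_k$. Consider the element $X=(\Delta(x_m-1))_m$ of the ultrapower $(M\tens M)^\omega$, and view $M$ inside this ultrapower as $M\otimes1$. For a matrix subalgebra $B$, put $X_B=\int_{\uu(B)}uXu^*\,du$. The limit in the statement equals $\norm{X_B}_2^2$, and it decreases when $B$ is enlarged.

Put $M_1=B'\cap M$, and let $Y$ be the element of minimal $2$-norm in the closed convex hull of $\{vX_Bv^*\mid v\in\uu(M_1)\}$. It commutes with $M_1$ and with $B$, hence with $M$. It also satisfies $\lim_\omega\norm{(\tau\otimes\mathrm{id})(Y_m)}_2=0$, because $X$ does. Inequality \eqref{eq.gap}, amplified by $\rl^2(M)$, gives $Y=0$.

So, if $X_B\ne0$, there is a $v\in\uu(M_1)$ with $\norm{vX_Bv^*-X_B}_2>\norm{X_B}_2$. After a small perturbation in $2$-norm, $v$ lies in a matrix subalgebra $B_1$ of the II$_1$ factor $M_1$. Put $B_2=B\vee B_1$. Since $v$ commutes with $X_{B_2}$, we get $2\norm{X_B-X_{B_2}}_2\ge\norm{X_B}_2$. As $X_{B_2}$ is an orthogonal projection of $X_B$, it follows that $\norm{X_{B_2}}_2^2\le\frac34\norm{X_B}_2^2$. We conclude by iterating.
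\end{proof}

Let $z$ be one of the $z_l$. For a self-adjoint contraction $a\in M$, and with $w=w_m$, put
$$\kappa_m(a)=azu_w^*-u_wz^*a,\qquad \Phi_m(a)=a\,\big(x_m\cdot\kappa_m(a)\big)\,u_w-az .$$
The vector $\Phi_m(p)$ will be the error in the first relation of \eqref{eq.rotation}. By \eqref{eq.basic},
\begin{equation}\label{eq.lip}
\norm{\Phi_m(a)-\Phi_m(a')}_2\le C_1\norm{a-a'}_2,\qquad\text{where }C_1=1+4\sup_m\norm{x_m}_2 .
\end{equation}
For a projection $p\in M$, we define $\mathrm{err}(p)=\lim_{m\to\omega}\norm{\Phi_m(p)}_2$. This number does not depend on the choice of $z$.

\begin{lemma}\label{lem.partition}
For every $\eps>0$, there are projections $p_1,\ldots,p_n\in M$ with sum $1$ such that $\sum_i\mathrm{err}(p_i)^2\le\eps^2$.
\end{lemma}

\begin{proof}
Let $p$ be a projection. Since $x_m(e)=1$, we have
$$\Phi_m(p)=\sum_{k\ne e}x_m(k)\,pu_kp\,z\,u_{w^{-1}k^{-1}w}-\sum_kx_m(k)\,pu_{kw}\,z^*\,pu_{k^{-1}w}.$$
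Put $Z_m=\sum_kx_m(k)\,u_{kw}\otimes u_{k^{-1}w}$, a vector of norm $\norm{x_m}_2$. The two sums are orthogonal, and so are the terms of the first one. Hence
$$\norm{\Phi_m(p)}_2^2=\sum_{k\ne e}|x_m(k)|^2\norm{pu_kp}_2^2+\norm{(p\otimes p)Z_m}_2^2 .$$

Let $B\cong\mathrm M_n(\cz)$ be a matrix subalgebra of $M$ with matrix units $e_{ij}$. Put $p_i=Ue_{ii}U^*$, where $U$ is Haar distributed in $\uu(B)$. Then
$$\ez\sum_ip_i\otimes p_i=\frac1{n+1}\Big(1+\sum_{i,j}e_{ij}\otimes e_{ji}\Big).$$
This operator has norm at most $2/(n+1)$. The same formula gives
$$\ez\sum_ip_iyp_i=\frac{y+nE_{B'\cap M}(y)}{n+1}\quad\text{for }y\in M.$$
As $\sum_i\norm{p_iyp_i}_2^2=\ip{\sum_ip_iyp_i}{y}$, we obtain
$$\ez\sum_i\norm{\Phi_m(p_i)}_2^2\le\frac{3\norm{x_m}_2^2}{n+1}+\sum_{k\ne e}|x_m(k)|^2\norm{E_{B'\cap M}(u_k)}_2^2 .$$
By \eqref{eq.lip}, the functions of $U$ under the expectation are uniformly bounded and equicontinuous. So the limit along $\omega$ commutes with the expectation. Choosing $B$ by Lemma \ref{lem.matrixalg}, with $n$ large, we get $\ez\sum_i\mathrm{err}(p_i)^2\le\eps^2$. Some value of $U$ therefore works.
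\end{proof}

\section{Proof of the main result}

We keep the notation of Section 5. We first absorb one row of a circular generator, then a whole generator, and then an arbitrary element of $\mm$.

\begin{lemma}\label{lem.row}
Let $z=z_l$, let $p\in M$ be a projection, $F\subset M$ a finite set and $\gamma>0$. There are $w\in\Gamma$ and $\theta\in\aut(\mm)$, fixing $z_{l'}$ for all $l'\ne l$, such that
\begin{enumerate}
\item $\norm{\theta(y)-y}_2\le\gamma$ for all $y\in F$;
\item $\norm{\theta((1-p)z)-(1-p)z}_2\le\gamma$;
\item $\norm{\theta(pu_w)-pz}_2\le\mathrm{err}(p)+\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta>0$, and choose a self-adjoint contraction $\pt\in\cz\Gamma$ with $\norm{\pt-p}_2\le\eta$. Then $\norm{\pt-\pt^{\,2}}_2\le3\eta$. For each $m$, write $D=D_m$ and $w=w_m$, and apply Theorem \ref{thm.flow} to $D$ and $\kappa=\kappa_m(\pt)$. We get a derivation $\delta$ and a flow $(\alpha_t)$, which fixes $z_{l'}$ for $l'\ne l$. Put $\theta=\alpha_{\pi/2}$. We have
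\begin{equation}\label{eq.speed}
\norm{\theta(y)-y}_2\le\tfrac\pi2\norm{\delta y}_2\quad\text{for all }y\in\cA .
\end{equation}
Below, $o(1)$ denotes a number or a vector of $\rl^2(\mm)$ that tends to $0$ as $m\to\omega$, with $\pt$ fixed.

By \eqref{eq.basic}, $\norm{\delta u_g}_2\le2\norm{D(g)}_2=o(1)$ for each fixed $g$. So $\delta\pt=o(1)$, and by \eqref{eq.speed} and density, $\theta$ tends to the identity pointwise on $M$. Since $D(w)=x_m+o(1)$, we also have
\begin{equation}\label{eq.first}
\pt\,\delta(u_w)=\pt z+\Phi_m(\pt)+o(1).
\end{equation}

Next we compute $\delta z$, which belongs to $\cz\Gamma$. For $g\in\Gamma$, formula \eqref{eq.delta} gives
$$\ip{\delta u_{gw}}{z}=\sum_kD(gw)(k)\,\tau(u_k\pt)\,\tau(u_{w^{-1}k^{-1}gw})=D(gw)(g)\,\tau(u_g\pt).$$
By the cocycle relation, $D(gw)(g)=D(g)(g)+D(w)(e)$. Using the skew-symmetry of $\delta$, we find
\begin{equation}\label{eq.second}
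\delta z=-\sum_g\big(D(g)(g)+D(w)(e)\big)\,\pt(g)\,u_{gw}=-\pt u_w+o(1),
\end{equation}
because $\pt$ has finite support and $D(w)(e)\to1$.

Put $a=\pt u_w$ and $b=\pt z$. From \eqref{eq.first}, \eqref{eq.second} and \eqref{eq.lip}, we get
\begin{align*}
\norm{\delta a-b}_2&\le\mathrm{err}(p)+C_1\eta+o(1),\\
\norm{\delta b+a}_2&\le3\eta+o(1),\\
\norm{\delta(z-b)}_2&\le3\eta+o(1).
\end{align*}
The derivative of $t\mapsto\alpha_t(a\sin t+b\cos t)$ is $\alpha_t\big((\delta a-b)\sin t+(\delta b+a)\cos t\big)$. Integrating from $0$ to $\pi/2$ yields
$$\norm{\theta(a)-b}_2\le\mathrm{err}(p)+(C_1+3)\eta+o(1).$$
By \eqref{eq.speed}, we also have $\norm{\theta(z-b)-(z-b)}_2\le5\eta+o(1)$. Replacing $\pt$ by $p$ in these two inequalities costs at most $2\eta$ in each. It remains to take $\eta$ small and then $m$ far enough along $\omega$.
\end{proof}

\begin{lemma}\label{lem.generator}
Let $z=z_l$, let $F\subset M$ be finite and $\eps>0$. There are $a\in M$ with $\norm a\le2$ and $\theta\in\aut(\mm)$, fixing $z_{l'}$ for all $l'\ne l$, such that $\norm{\theta(a)-z}_2\le2\eps$ and $\norm{\theta(y)-y}_2\le\eps$ for all $y\in F$.
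\end{lemma}

\begin{proof}
Take $p_1,\ldots,p_n$ from Lemma \ref{lem.partition}, and let $\gamma=\eps/(4n^2)$. For $i=1,\ldots,n$ in turn, apply Lemma \ref{lem.row} to $p_i$, to $\gamma$ and to the finite set
$$F\cup\{p_1,\ldots,p_n\}\cup\{y_1,\ldots,y_{i-1}\}.$$
This gives an automorphism $\theta_i$ and an element $y_i=p_iu_{w(i)}$, with $w(i)\in\Gamma$. For $j\ne i$, we have $p_jz=p_j(1-p_i)z$, so $\theta_i$ moves $p_jz$ by at most $3\gamma$.

Put $\theta=\theta_1\circ\cdots\circ\theta_n$. It moves the elements of $F$ and the $p_i$ by at most $n\gamma$. The automorphisms $\theta_j$ with $j>i$ almost fix $y_i$, and those with $j<i$ almost fix $p_iz$. Hence $r_i=\theta(y_i)-p_iz$ satisfies
$$\norm{r_i}_2\le\mathrm{err}(p_i)+3n\gamma .$$
Moreover, $\norm{(1-p_i)r_i}_2\le\norm{(1-p_i)\theta(p_i)}_2\le n\gamma$. The vectors $p_ir_i$ are orthogonal, so
$$\Big\Vert\theta\Big(\sum_iy_i\Big)-z\Big\Vert_2=\Big\Vert\sum_ir_i\Big\Vert_2\le\eps+3n^{3/2}\gamma+n^2\gamma\le2\eps .$$
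We can therefore take $a=\theta^{-1}(E_{\theta(M)}(z))$.
\end{proof}

\begin{lemma}\label{lem.element}
Let $x\in\mm$, let $F\subset M$ be finite and $\eps>0$. There are $\theta\in\aut(\mm)$ and $a\in M$, with $\norm a\le\norm x$, such that $\norm{\theta(a)-x}_2\le\eps$ and $\norm{\theta(y)-y}_2\le\eps$ for all $y\in F$.
\end{lemma}

\begin{proof}
Approximate $x$ within $\eps/2$ by a $*$-polynomial in $z_1,\ldots,z_n$ and the elements of a finite set $F_0\subset M$. For $l=1,\ldots,n$ in turn, apply Lemma \ref{lem.generator} to $z_l$ and to $F\cup F_0\cup\{a_1,\ldots,a_{l-1}\}$, with a tolerance $\gamma>0$. Call the results $\theta_l$ and $a_l$, and put $\theta=\theta_1\circ\cdots\circ\theta_n$.

Then $\theta$ moves the elements of $F\cup F_0$ by at most $n\gamma$. Since $\theta_j(z_l)=z_l$ for $j<l$, we also have $\norm{\theta(a_l)-z_l}_2\le(n+1)\gamma$. A polynomial is uniformly $\norm\cdot_2$-continuous on bounded sets, and $\norm{a_l}\le2$. So, for small $\gamma$, the element $x$ is within $\eps$ of $\theta(M)$. Take $a=\theta^{-1}(E_{\theta(M)}(x))$.
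\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $(b_k)_{k\ge1}$ be a $\norm\cdot_2$-dense sequence in the unit ball of $M$. Let $(d_k)_{k\ge1}$ be a $\norm\cdot_2$-dense sequence in the unit ball of $\mm$ in which every term is repeated infinitely often. Starting from $\pi_0=\mathrm{id}$, we construct $\pi_k\in\aut(\mm)$ and contractions $a_k\in M$ such that
\begin{align*}
&\norm{\pi_k(a_k)-d_k}_2\le2^{-k},\\
&\norm{\pi_k(y)-\pi_{k-1}(y)}_2\le2^{-k}\quad\text{for }y\in\{b_1,\ldots,b_k,a_1,\ldots,a_{k-1}\}.
\end{align*}
To do so, apply Lemma \ref{lem.element} to $\pi_{k-1}^{-1}(d_k)$ and put $\pi_k=\pi_{k-1}\circ\theta$.

For every $y\in M$, the bounded sequence $\pi_k(y)$ converges in $2$-norm. The limit $\pi:M\to\mm$ is a trace-preserving $*$-homomorphism, so it is normal and injective. Since $\norm{\pi(a_k)-d_k}_2\le2^{1-k}$, the von Neumann algebra $\pi(M)$ contains every $d_k$. Thus $\pi$ is an isomorphism of $\rl\Gamma$ onto $\mm\cong\rl\Gamma*\rl\fz_\infty$.

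It follows that $\rl(\Gamma*\fz_n)\cong\rl\Gamma*\rl\fz_\infty*\rl\fz_n\cong\rl\Gamma$ for $1\le n\le\infty$. If $H$ is a countably infinite abelian group, there is a trace-preserving isomorphism $\rl H\cong\rl\zz$, so that also $\rl(\Gamma*H)\cong\rl\Gamma$. Now $H$ is the centralizer in $\Gamma*H$ of any of its non-trivial elements. Hence a given countable group is isomorphic to $\Gamma*H$ for at most countably many isomorphism types of $H$. There are $2^{\aleph_0}$ such types, so the groups $\Gamma*H$ fall into $2^{\aleph_0}$ isomorphism classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.examples}]
Combine Proposition \ref{prop.examples} and Theorem \ref{thm.main}.
\end{proof}

\end{document}
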